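\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{eg}{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Computing the algebraic leaves of plane foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem, which goes back to Darboux and Poincar\'e, of finding all the invariant algebraic curves of a foliation of the complex projective plane. We show that on a reduction of singularities the classes of these curves lie in finitely many arithmetic progressions, which have the same step and are computed by linear algebra. We deduce an algorithm that returns either a rational first integral or the complete list of invariant curves. It allows arbitrary singularities and is given no bound on the degree or the genus. It stops on every foliation without diffuse invariant measure and on every transversely projective foliation. We know no foliation outside these two classes, but we do not prove that there is none.

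\medskip\noindent
\emph{Mathematics Subject Classification.} 37F75, 32S65, 34M15, 14Q10.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\F$ be a holomorphic foliation of degree $d$ on $\PP^2=\PP^2(\C)$. It is induced by a homogeneous vector field $\mathrm Z$ of degree $d$ on $\C^3$, to which one may add any multiple of the radial field $\mathrm R$ of the same degree. The singular points of $\F$ are finite in number, and their Milnor numbers add up to $d^2+d+1$. An irreducible curve $P=0$ is \emph{invariant} if $P$ divides $\mathrm Z(P)$. By work of Darboux and Jouanolou \cite{Da,Jo}, either $\F$ has finitely many invariant curves or it has a rational first integral. The invariant curves of a given degree can be found by elimination. To find all of them, one must compute from the equation a bound for their degrees. This is the Poincar\'e problem for invariant curves \cite{Po}.

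The question arises whenever an explicit foliation is studied. For instance, Cerveau, D\'eserti, Garba Belko and Meziani \cite{CDGM} found that one quadratic foliation with a single singular point,
\[
\F_4:\qquad (x+y^2-x^2y)\,\dd y+x(x+y^2)\,\dd x=0,
\]
has no invariant curve. They combined a degree bound of Cerveau and Lins Neto \cite{CL} with a computer calculation. Such bounds are available when no singular point is \emph{dicritical}, that is, when no singular point has infinitely many separatrices. In that case the degree is at most $d+2$, by a theorem of Carnicer \cite{Ca}.

With dicritical points there is no bound in terms of $d$, even in the absence of a rational first integral \cite{MO}. Nor is there a bound in terms of $d$ and the analytic types of the singularities \cite{LN}. The known bounds use information on the unknown curve, such as its singularities \cite{CC} or its genus \cite{Pe2,PS,XZ}, or they concern foliations with a first integral of a special kind \cite{GM,CLP}.

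Our main result needs no information on the curve and no assumption on the singularities. An \emph{invariant current} is a closed positive $(1,1)$-current $T$ such that $T\wedge\omega=0$ for the local $1$-forms $\omega$ defining $\F$. It is \emph{diffuse} if it is nonzero and gives no mass to any algebraic curve. Diffuse invariant currents correspond to holonomy-invariant transverse measures without atoms. The definition of a transversely projective foliation is recalled in \S\ref{s:proj}; this class contains all the foliations with a Liouvillian first integral.

\begin{theorem}\label{t:main}
There is an algorithm which takes as input a foliation $\F$ of $\PP^2$ with coefficients in $\Qb\subset\C$. When it stops, it returns either a rational first integral of $\F$ or the finite list of all the invariant curves of $\F$. It stops in each of the following cases:
\begin{enumerate}
\item $\F$ has no diffuse invariant current;
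\item $\F$ is transversely projective.
\end{enumerate}
\end{theorem}

The foliations known to us that carry a diffuse invariant current come from fibrations, closed $1$-forms, Riccati equations and Hilbert modular varieties or their quaternionic analogues. All of them are transversely projective. So we know no input on which the algorithm fails to stop. \emph{We do not prove that there is none}, and in this respect Theorem~\ref{t:main} falls short of a complete solution. Theorem~\ref{t:obstruction} lists the strong conditions that such an input would have to satisfy.

The proof starts from a statement with no exception. Let $\pi\colon X\to\PP^2$ be the minimal reduction of singularities of $\F$, and let $H$ be the pull-back of a line. Let $\mathscr S$ be the finite set of formal separatrices at the singular points of the foliation on $X$. For an invariant curve $C\subset X$, let $S(C)\subset\mathscr S$ be the set of its branches at these points.

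\begin{theorem}\label{t:classes}
There are a class $L\in\Pic X$, a set $\Sigma$ of subsets of $\mathscr S$, and classes $V_S\in\Pic X$ for $S\in\Sigma$, with the following properties.
\begin{enumerate}
\item Either $L=0$, or $L^2=0$ and $L\cdot H>0$.
\item Every invariant curve $C$ satisfies $L\cdot C=0$, $S(C)\in\Sigma$ and
\[
[C]=V_{S(C)}+aL\qquad\text{for some }a\in\Z.
\]
\end{enumerate}
If $\F$ is defined over $\Qb$, these data are computed by solving linear systems.
\end{theorem}

Thus, however many dicritical points there are, only one integer $a$ is unknown. In two situations this is already enough.

\begin{corollary}\label{c:two}
Let $\F$ be a foliation of degree $d$ defined over $\Qb$.
\begin{enumerate}
\item If the Milnor numbers of the non-reduced singular points of $\F$ in $\PP^2$ add up to at most $d$, then $L=0$. The degree of an invariant curve is then one of the numbers $V_S\cdot H$.
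\item For every $\F$ and every $g$, one can compute a bound for the degree of the invariant curves of geometric genus at most $g$.
\end{enumerate}
\end{corollary}

Theorem~\ref{t:classes} is proved in \S\ref{s:classes}. It is known that the cofactor $\mathrm Z(P)/P$ can take only a few values at a non-dicritical singular point, and this has been used to search for invariant curves \cite{CGG,Cof}. At a dicritical point it can take infinitely many values. We observe that the resulting indeterminacy lies in a totally isotropic subspace of $H^2(X,\C)$. The argument is the one used in Bott's vanishing theorem \cite{Bo}. By the Hodge index theorem, this subspace contains at most one real line. The geometry of $\Pic X$ was used earlier in the search for first integrals, notably by Galindo and Monserrat \cite{GM}.

In \S\ref{s:bound} we bound $a$, arguing according to the nature of $L$. If a multiple of $L$ is effective, we use heights on the Picard group of a curve, in the spirit of Risch's work on integration \cite{Ri}. If $L$ contains no invariant current, Sullivan's duality \cite{Su} gives a differential form that bounds $a$, and such a form can be found by a finite search. In the transversely projective case we use the structure theorem of Loray, Pereira and Touzet \cite{LPT}. The algorithm is assembled in \S\ref{s:algo}.

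\section{The classes of invariant curves}\label{s:classes}

\subsection{Notation}\label{s:notation}

We refer to \cite{Br} for foliations on surfaces. We write $\F$ also for the foliation on $X$. Its singular points are \emph{reduced}: the linear part of a local generator has eigenvalues $\lambda_1\neq0$ and $\lambda_2$ with $\lambda_2/\lambda_1\notin\Q_{>0}$. Such a point has exactly two formal separatrices, which are smooth and transverse. An invariant curve is always irreducible, and the \emph{degree} of a curve $C\subset X$ is $H\cdot C$.

Let $K_\F$ and $N^*_\F$ be the cotangent and conormal bundles of $\F$. Locally $\F$ is generated by a vector field $v=A\partial_x+B\partial_y$ with isolated zeros. We write $v^*$ for the dual generator of $K_\F$, and $I=(A,B)$ for the ideal of the singular scheme. Contraction with $v$ gives an exact sequence
\begin{equation}\label{e:seq}
0\longrightarrow N^*_\F\longrightarrow\Omega^1_X\longrightarrow I\cdot K_\F\longrightarrow0 .
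\end{equation}

Since $X$ is rational, $H^1(X,\OO_X)=0$, linear and numerical equivalence coincide, and
\[
\Pic X\otimes\C=H^1(X,\Omega^1_X)=H^2(X,\C).
\]
A class of $\Pic X$ is \emph{$\Q$-effective} if it has an effective positive multiple. This holds as soon as the class is a finite nonnegative real combination of curves, because a nonempty rational polyhedron has a rational point. We use the Hodge index theorem in the following form: on a smooth projective surface, two nonzero orthogonal real $(1,1)$-classes of nonnegative square are proportional.

Over $\Qb$ we use freely the standard algorithms for factorization, elimination, normalization and cohomology of coherent sheaves. We also use Tarski's decision procedure over the real algebraic numbers.

\subsection{An isotropic subspace}

Let
\[
\rho\colon H^1(X,\Omega^1_X)\longrightarrow H^1(X,I\cdot K_\F)
\]
be the map induced by \eqref{e:seq}.

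\begin{pro}\label{p:iso}
The kernel of $\rho$ is totally isotropic for the intersection form. Consequently $\Pic X\cap\ker\rho=\Z L$, where either $L=0$, or $L^2=0$ and $L\cdot H>0$.
\end{pro}

\begin{proof}
The kernel of $\rho$ is the image of $H^1(X,N^*_\F)$. The intersection form is the cup product
\[
H^1(X,\Omega^1_X)\times H^1(X,\Omega^1_X)\longrightarrow H^2(X,\Omega^2_X)
\]
induced by the wedge product. The wedge product vanishes on $N^*_\F\otimes N^*_\F$, since $N^*_\F$ has rank one. This proves the first assertion.

By the Hodge index theorem, a totally isotropic subgroup of $\Pic X$ has rank at most one, and a nonzero isotropic class is not orthogonal to $H$. We choose the sign of the generator accordingly.
\end{proof}

This defines $L$. When $L\neq0$, it lies in the closure of the positive cone, so it meets every K\"ahler class positively.

\begin{lem}\label{l:orth}
Let $\varphi\colon Y\to X$ be a generically finite morphism from a smooth projective surface.
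\begin{enumerate}
\item If $C\subset Y$ is invariant by $\varphi^*\F$, then $\varphi^*L\cdot C=0$.
\item If $\Omega$ is a holomorphic $1$-form on $Y$ that vanishes on the leaves of $\varphi^*\F$, then $\varphi^*L\cup[\Omega]=0$ in $H^3(Y,\C)$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $\varphi^*L\in H^1(Y,\Omega^1_Y)$ comes from $H^1(Y,\varphi^*N^*_\F)$. The forms in the image of $\varphi^*N^*_\F\to\Omega^1_Y$ vanish on the leaves of $\varphi^*\F$. So they restrict to zero on the normalization of $C$, and their wedge product with $\Omega$ is zero.
\end{proof}

\subsection{Contribution of the separatrices}

Let $\gamma\in\mathscr S$ be a formal separatrix at a point $q$, with reduced equation $f_\gamma$, and write $v(f_\gamma)=k_\gamma f_\gamma$. If $f_\gamma$ is multiplied by a unit $u$, then $k_\gamma$ changes by $v(u)/u$, which lies in $I$. Therefore
\[
r_\gamma=k_\gamma v^*\bmod I
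\]
is a well defined section of $K_\F/I\cdot K_\F$, supported at $q$. It depends only on a finite jet of $\gamma$, because $I$ contains a known power of the maximal ideal. Let
\[
\delta\colon H^0(X,K_\F/I\cdot K_\F)\longrightarrow H^1(X,I\cdot K_\F)
\]
be the connecting homomorphism.

\begin{pro}\label{p:class}
Every invariant curve $C$ satisfies
\[
\rho([C])=\sum_{\gamma\in S(C)}\delta(r_\gamma).
\]
\end{pro}

\begin{proof}
Let $f_i$ be reduced equations of $C$ on an open cover of $X$. As $C$ is invariant, the restriction of $\dd f_i/f_i$ to the leaves is a regular section $\kappa_i$ of $K_\F$. The class $[C]$ is represented by the cocycle $\dd\log(f_j/f_i)$. Hence $\rho([C])$ is represented by $\kappa_j-\kappa_i$, that is, $\rho([C])=\delta(r)$ with $r=(\kappa_i\bmod I)$.

In the completed local ring of a singular point, $f_i$ is the product of a unit and of the $f_\gamma$ for the branches $\gamma$ of $C$ at this point. So $r=\sum_{\gamma\in S(C)}r_\gamma$.
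\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:classes}]
For each $S\subset\mathscr S$, consider the equation
\[
\rho(V)=\sum_{\gamma\in S}\delta(r_\gamma),\qquad V\in\Pic X .
\]
Let $\Sigma$ be the set of those $S$ for which it has a solution, and let $V_S$ be one solution. By Proposition~\ref{p:iso}, the solutions form the coset $V_S+\Z L$. The two assertions follow from Propositions~\ref{p:iso} and~\ref{p:class}, and from Lemma~\ref{l:orth} applied to the identity.

If $\F$ is defined over $\Qb$, we can compute $X$, the jets of the separatrices, and the maps $\rho$ and $\delta$. The equation above is then a linear system with integer unknowns and coefficients in a number field. Expanding the coefficients in a basis of this field gives a linear system over $\Z$.
\end{proof}

\begin{lem}\label{l:finite}
If $\F$ has infinitely many invariant curves, then $L$ is nonzero and $\Q$-effective.
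\end{lem}

\begin{proof}
A separatrix is a branch of at most one irreducible curve. So some invariant curve $C$ has $S(C)=\emptyset$. Its class lies in $\ker\rho$, and is therefore a positive multiple of $L$.
\end{proof}

\begin{eg}
The comparison of cofactors modulo $I$ recovers by hand the fact that $\F_4$ has no invariant curve. Here $X=\PP^2$, the line at infinity is not invariant, and
\[
v=(x+y^2-x^2y)\,\partial_x-x(x+y^2)\,\partial_y .
\]
The only singular point is a saddle-node at the origin. There $\OO/I\simeq\C[y]/(y^7)$, with $x\equiv-y^2+y^5$.

In suitable formal coordinates $v=u\,\big(s(1+\lambda t^6)\partial_s+t^7\partial_t\big)$, where $u$ is a unit. The separatrices $t=0$ and $s=0$ have cofactors $k_1=ut^6$ and $k_2=u(1+\lambda t^6)$. Modulo $I$ we get
\[
k_1\equiv cy^6\quad(c\neq0),\qquad k_2+7k_1\equiv\operatorname{div}v=1-4xy .
\]
The cubic part of $v$ is $-xy(x\partial_x+y\partial_y)$. So an invariant curve of degree $m$ has a cofactor of the form $c_0+c_1x+c_2y-mxy$. Modulo $I$ this cofactor equals $\varepsilon_1k_1+\varepsilon_2k_2$, with $\varepsilon_i\in\{0,1\}$. The elements $1,y,x,xy,y^6$ are linearly independent modulo $I$. Hence $\varepsilon_1=7\varepsilon_2$ and $m=4\varepsilon_2$, which forces $m=0$.
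\end{eg}

\subsection{Foliations with few non-reduced singularities}

\begin{proof}[Proof of Corollary~\ref{c:two}(1)]
Suppose that $L\neq0$ and put $m=L\cdot H$. Let $g_{ij}$ be transition functions of $L$. Since $\rho(L)=0$, the restriction of the cocycle $\dd\log g_{ij}$ to the leaves is a coboundary in $I\cdot K_\F$. This means that $L$ has a connection along $\F$ whose local connection forms lie in $I\cdot K_\F$.

Outside the non-reduced singular points, $\pi$ is an isomorphism and $L$ is $\OO(m)$. By Hartogs' theorem we obtain a connection along $\F$ on $\OO_{\PP^2}(m)$. The field $\mathrm Z$ also defines such a connection, namely $P\mapsto\mathrm Z(P)$. The two differ by a homogeneous polynomial $K$ of degree $d-1$. Replacing $\mathrm Z$ by $\mathrm Z+(K/m)\mathrm R$, we may assume that they are equal.

Let $q$ be a reduced singular point, lying in the chart $x_0\neq0$, say. In the trivialization $x_0^m$ the connection form is $m\,\mathrm Z(x_0)/x_0$, so $\mathrm Z(x_0)$ lies in $I$ near $q$. The functions $\mathrm Z(x_j/x_0)$ generate $I$. Hence the three components of $\mathrm Z$ lie in $I$ near $q$.

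By hypothesis, the Milnor numbers of the reduced points add up to more than $d^2$. By B\'ezout's theorem, the components of $\mathrm Z$ have a common factor. This is impossible, since $\F$ has isolated singularities.
\end{proof}

\section{Bounding the degree when $L\neq0$}\label{s:bound}

Throughout this section $\F$ is defined over $\Qb$ and $L\neq0$. An upper bound for the integer $a$ of Theorem~\ref{t:classes} gives an upper bound for the degree. We describe several kinds of finite data from which such a bound can be computed.

\subsection{The case where $L$ is $\Q$-effective}

\begin{lem}\label{l:pic}
Let $Y$ be a projective curve over $\Qb$, possibly reducible or non-reduced, and let $A,B\in\Pic Y$. One can compute the order of $B$, finite or infinite. If it is infinite, one can compute a bound for $|a|$ valid for every integer $a$ such that $A\otimes B^a$ is trivial.
\end{lem}

\begin{proof}
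Let $n\colon\widetilde Y\to Y_{\rm red}$ be the normalization and $\mathcal N$ the nilradical of $\OO_Y$. The group $\Pic Y$ has a filtration with the following successive quotients (see \cite[\S9.2]{BLR}):
\begin{enumerate}
\item the group $\Z^s$ of degrees on the components of $\widetilde Y$;
\item the product of the Jacobians of these components;
\item the cokernel of $H^0(\widetilde Y,\OO^*)\to H^0\big(Y_{\rm red},n_*\OO^*_{\widetilde Y}/\OO^*_{Y_{\rm red}}\big)$, which is the product of a torus and a vector group;
\item the kernel of $\Pic Y\to\Pic Y_{\rm red}$.
\end{enumerate}
Locally constant functions lift from $Y_{\rm red}$ to $Y$. So the last group is $H^1(Y,1+\mathcal N)$, which the logarithm identifies with the vector space $H^1(Y,\mathcal N)$.

Given a line bundle in one step of the filtration, we can compute its image in the corresponding quotient and decide whether this image is zero. Each quotient carries a function $h\geq0$ which vanishes exactly on torsion points, can be computed to any precision, and satisfies $h(ax)=|a|^\epsilon h(x)$ with $\epsilon\in\{1,2\}$. Take a norm on $\Z^s$ and on vector groups, the Weil height on tori, and the N\'eron--Tate height on Jacobians (see \cite{Mu} for its computation). To decide whether $x$ is torsion, we compute in parallel the multiples of $x$ and approximations of $h(x)$.

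We now go down the filtration, replacing $B$ by a power whenever its image is torsion. Either we find the order of $B$, or we find $r\geq1$ and a step of the filtration that contains $B^r$, with $h(B^r)>0$. In the second case, suppose that $A\otimes B^a$ is trivial. Then $A^r$ lies in the same step, which we can test, and $|a|^\epsilon=h(A^r)/h(B^r)$.
\end{proof}

\begin{pro}\label{p:eff}
From an integer $n\geq1$ and a divisor $D\in|nL|$, one can compute a bound for the degrees of all the invariant curves.
\end{pro}

\begin{proof}
The components of $D$ have degree at most $H\cdot D$. Let $C$ be any other invariant curve, of class $V_S+aL$. Since $C\cdot D=0$, it is disjoint from $D$. So $V_S+aL$ is trivial on every curve $Y$ supported on $D$.

If $L$ has infinite order on $D_{\rm red}$, Lemma~\ref{l:pic} bounds $a$. Otherwise let $r$ be its order, and put $Y=rD$. The restriction of $rL$ to $Y$ lies in the kernel of $\Pic Y\to\Pic Y_{\rm red}$, which is a vector space. If this restriction is nontrivial, it has infinite order, and Lemma~\ref{l:pic} again bounds $a$.

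If it is trivial, so is $\OO_Y(Y)$. Consider the exact sequence
\[
0\longrightarrow\OO_X\longrightarrow\OO_X(Y)\longrightarrow\OO_Y(Y)\longrightarrow0 .
\]
As $H^1(X,\OO_X)=0$, the bundle $\OO_X(Y)$ has a section with no zero on $Y$. So $Y$ is a fibre of a morphism $X\to\PP^1$. The curve $C$ misses this fibre, hence lies in another one, and $H\cdot C\leq H\cdot Y$.
\end{proof}

\begin{lem}\label{l:RR}
If $L$ is not $\Q$-effective, then $L$ is nef and $K_X\cdot L>0$.
\end{lem}

\begin{proof}
The class $L$ is pseudo-effective and $L^2=0$. If it were not nef, the positive part of its Zariski decomposition would have positive square, and $L$ would be big.

Since $(K_X-L)\cdot H<0$, we have $h^2(L)=0$. The Riemann--Roch formula then gives $0=h^0(L)\geq1-\frac12K_X\cdot L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:two}(2)]
If $L=0$, apply Theorem~\ref{t:classes}. If $L\neq0$ and $K_X\cdot L\leq0$, then $L$ is $\Q$-effective by Lemma~\ref{l:RR}. We find $D$ by trying $n=1,2,\dots$ and apply Proposition~\ref{p:eff}.

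Suppose that $K_X\cdot L>0$, and let $\nu$ be the number of singular points of $\F$ on $X$. An invariant curve $C$ of class $V_S+aL$ has at most $\nu$ singular points, all of them nodes. From $L\cdot C=L^2=0$ we get $C^2=V_S^2$. If $C$ has geometric genus at most $g$, adjunction gives
\[
a\,K_X\cdot L\leq 2g-2+2\nu-V_S^2-K_X\cdot V_S .\qedhere
\]
\end{proof}

\subsection{The case where $L$ contains no invariant current}

Fix a K\"ahler form $\kappa$ on $X$, and let $J$ be the complex structure. Let $\mathscr P$ be the set of tangent vectors $\xi$ such that $\kappa(\xi,J\xi)=1$ and $\omega(\xi)=0$, where $\omega$ is a local generator of $N^*_\F$. Over a singular point, $\mathscr P$ contains all the unit vectors. This set is compact.

\begin{defi}
A smooth closed real $2$-form $\Theta$ on $X$ is a \emph{barrier} if $[\Theta]\cdot L<0$ and $\Theta(\xi,J\xi)>0$ for every $\xi\in\mathscr P$.
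\end{defi}

A barrier has positive integral on every invariant curve. So a curve of class $V_S+aL$ can be invariant only if
\begin{equation}\label{e:barrier}
a<\frac{[\Theta]\cdot V_S}{|[\Theta]\cdot L|}.
\end{equation}

\begin{pro}\label{p:barrier}
If $L$ is not the class of an invariant current, there is a barrier. Moreover, there is a search which stops whenever a barrier exists, and which then returns a bound for the degrees of all the invariant curves.
\end{pro}

\begin{proof}
The first assertion follows Sullivan \cite{Su}. Put $c=L\cdot[\kappa]>0$. A probability measure $\mu$ on $\mathscr P$ defines a current
\[
T_\mu(\Theta)=c\int\Theta(\xi,J\xi)\,\dd\mu(\xi).
\]
It is positive of type $(1,1)$, and it satisfies $T_\mu\wedge\omega=0$ and $T_\mu(\kappa)=c$. These currents form a convex set $\mathscr K$, compact in the weak topology. The closed real currents of class $L$ form a closed affine subspace $\mathscr A$. By hypothesis, $\mathscr K\cap\mathscr A=\emptyset$.

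By the Hahn--Banach theorem there are a smooth real $2$-form $\Theta_0$ and a real number $t$ such that
\[
\sup_{T\in\mathscr A}T(\Theta_0)<t<\min_{T\in\mathscr K}T(\Theta_0).
\]
A linear function bounded above on an affine space is constant on it. So $\Theta_0$ is annihilated by the exact currents, which means that it is closed, and $[\Theta_0]\cdot L<t$. Evaluating on Dirac measures, we see that $\Theta_0-(t/c)\kappa$ is a barrier.

For the search, choose very ample classes $A_1,\dots,A_s$ spanning $H^2(X,\mathbb R)$, and corresponding projective embeddings over $\Qb$. Let $\kappa_j$ be the pull-back of $i\partial\bar\partial\log\|z\|^2$ by the $j$-th embedding. Its class is $2\pi A_j$. Representing the points of a projective space by Hermitian projectors, we also embed $X$ as a real algebraic submanifold of some $\mathbb R^M$.

Consider the countable family of closed forms
\[
\sum_j q_j\kappa_j+\dd\beta ,
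\]
where $q_j\in\Q$ and $\beta$ is the restriction of a polynomial $1$-form on $\mathbb R^M$ with rational coefficients. By the Weierstrass theorem, this family is uniformly dense among the smooth closed real $2$-forms. Being a barrier is an open condition, so the family contains a barrier if one exists. For a given member, this condition is a first-order statement over the real algebraic numbers, and so it can be decided. We test the members one after another, and we apply \eqref{e:barrier} to the first barrier found.
\end{proof}

\begin{lem}\label{l:diffuse}
Suppose that $L$ is not $\Q$-effective and is the class of an invariant current $T$. Then $L$ is the class of a diffuse invariant current.
\end{lem}

\begin{proof}
Consider Siu's decomposition \cite{Si}
\[
T=\sum_i\lambda_i[C_i]+T',
\]
where $\lambda_i>0$ and $T'$ is a closed positive current giving no mass to curves. The identity $T\wedge\omega=0$ holds between measures, so the curves $C_i$ and the current $T'$ are invariant. By Lemma~\ref{l:finite} the sum is finite. Since $L$ is not $\Q$-effective, $T'\neq0$.

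On a surface, the class of a closed positive current giving no mass to curves is nef. Moreover $[T']\cdot L=L^2-\sum\lambda_i\,C_i\cdot L=0$. By the Hodge index theorem, $[T']$ is a positive multiple of $L$.
\end{proof}

\subsection{The transversely projective case}\label{s:proj}

The foliation $\F$ is \emph{transversely projective} if there are rational $1$-forms $\omega_0,\omega_1,\omega_2$, with $\omega_0$ defining $\F$, such that
\[
\dd\omega_0=\omega_0\wedge\omega_1,\qquad \dd\omega_1=\omega_0\wedge\omega_2,\qquad \dd\omega_2=\omega_1\wedge\omega_2 .
\]

\begin{thm}[{Loray--Pereira--Touzet \cite[Theorem D]{LPT}}]\label{t:LPT}
A transversely projective foliation of codimension one on a projective manifold satisfies at least one of the following.
\begin{enumerate}
\item Its pull-back by a generically finite morphism is defined by a closed rational $1$-form.
\item It is the pull-back, by a rational map, of a Riccati foliation on a ruled surface.
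\item It is the pull-back, by a rational map, of one of the tautological foliations of a polydisk Shimura modular orbifold.
\end{enumerate}
\end{thm}

We take the three cases in turn.

\begin{lem}\label{l:closed}
Suppose that $\varphi^*\F$ is defined by a closed rational $1$-form $\Omega$, where $\varphi\colon Y\to X$ is generically finite and $Y$ is a smooth projective surface. Then $L$ is $\Q$-effective.
\end{lem}

\begin{proof}
Put $M=\varphi^*L$, a nonzero class of square zero. The polar components of $\Omega$ are invariant, so they are orthogonal to $M$ by Lemma~\ref{l:orth}.

Suppose first that $\Omega$ has poles. It is enough to find a nonzero effective real divisor $P$, supported on the poles, with $P^2\geq0$. Indeed, $P$ is then numerically a positive multiple of $M$ by the Hodge index theorem, and $\varphi_*P$ is a positive multiple of $L$.

If some residue of $\Omega$ is nonzero, we use the fact that the residue divisor is numerically trivial. Its real part or its imaginary part is a nonzero numerically trivial divisor $P-P'$, where $P$ and $P'$ are effective without common component. Both are nonzero, and $P^2=P\cdot P'\geq0$.

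If all the residues vanish, $\Omega$ has local meromorphic primitives \cite{CM}, which differ by constants. Let $P$ be their polar divisor. They define a section of $\OO_P(P)$ which does not vanish identically on any component $P_i$ of $P$. So $P\cdot P_i\geq0$ for every $i$, and $P^2\geq0$.

Suppose now that $\Omega$ is holomorphic. The class $\xi$ of $i\Omega\wedge\overline\Omega$ is nonzero and has square zero. By Lemma~\ref{l:orth} it is orthogonal to $M$, so it is proportional to $M$. The space
\[
W=\{\alpha\in H^1(Y,\Q):\ \alpha\cup M=0\}
\]
is a Hodge substructure, and $\Omega\in W^{1,0}$ by Lemma~\ref{l:orth}. Every $\alpha\in W^{1,0}$ satisfies $\int\alpha\wedge\overline\alpha\wedge\Omega\wedge\overline\Omega=0$, hence $\alpha\wedge\Omega=0$.

If $\dim W^{1,0}\geq2$, the quotient of two independent elements is a rational first integral, since both forms are closed. If $\dim W^{1,0}=1$, then $W$ has rank two and the periods of $\Omega$ form a lattice. Integration then gives a morphism onto an elliptic curve, constant on the leaves. In both cases the leaves of $\F$ are algebraic, and Lemma~\ref{l:finite} applies.
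\end{proof}

\begin{defi}
A \emph{Riccati presentation} of $\F$ consists of $s,y\in\Qb(X)$ with $\dd s\wedge\dd y\neq0$, and of $r\in\Qb(s)$, such that $\F$ is defined by $\dd y+(y^2-r)\,\dd s$ and the equation
\begin{equation}\label{e:ric}
y'+y^2=r(s)
\end{equation}
has at most one solution algebraic over $\Qb(s)$.
\end{defi}

\begin{lem}\label{l:ric}
One can decide whether a given triple $(s,y,r)$ is a Riccati presentation. From a Riccati presentation one can compute a bound for the degrees of all the invariant curves. If $\F$ is in case \emph{(2)} of Theorem~\ref{t:LPT} and $L$ is not $\Q$-effective, then $\F$ has a Riccati presentation.
\end{lem}

\begin{proof}
Kovacic's algorithm \cite{Ko} either proves that \eqref{e:ric} has no algebraic solution or returns one, say $y_0$. If $y_0$ is not rational, a conjugate of $y_0$ is a second solution. If $y_0$ is rational, the substitution $z=1/(y-y_0)$ turns \eqref{e:ric} into $z'=2y_0z+1$. By averaging conjugates, this equation has an algebraic solution if and only if it has a rational one, and this can be decided. This proves the first assertion.

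Let $C$ be an invariant curve which is not a pole of $s$, $y$ or $r(s)$, nor a zero of $\dd s\wedge\dd y$. The map $(s,y)$ is \'etale at the general point of $C$, and it sends $C$ onto the graph of an algebraic solution of \eqref{e:ric}. So the solution $y_0$ exists, and $C$ is a zero of $y-y_0(s)$. Thus every invariant curve lies in an explicit divisor.

In case (2) the rational map is dominant, since otherwise the leaves would be algebraic and Lemma~\ref{l:finite} would apply. The base of the ruled surface is rational, because $X$ is. After a change of the fibre coordinate, $\F$ is defined by $\dd y+(y^2-r)\,\dd s$, with $s,y,r$ defined over $\C$. Once their degrees are fixed, this is a constructible condition over $\Qb$. So we may take $s,y,r$ over $\Qb$.

If \eqref{e:ric} had two algebraic solutions $y_1,y_2$, the closed form
\[
\dd\log\frac{y-y_1}{y-y_2}+(y_1-y_2)\,\dd s
\]
would define $\F$ on a generically finite cover. Lemma~\ref{l:closed} excludes this.
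\end{proof}

For case (3) we use the modular description of polydisk Shimura orbifolds given by Corlette and Simpson \cite[\S9]{CS}. Such an orbifold has a finite cover carrying a family of abelian varieties with an action of a number field $E$, for which $H^1$ has rank two over $E$. The Kodaira--Spencer map of this family is injective. Each factor of the polydisk is the period domain of an eigenspace of $E$ with Hodge numbers $(1,1)$. The corresponding tautological foliation consists of the directions along which the Hodge line of this eigenspace is parallel.

\begin{defi}
A \emph{modular presentation} of $\F$ consists of the following data over $\Qb$:
\begin{itemize}
\item an \'etale morphism $U\to X$, where $U$ is an irreducible affine surface;
\item an abelian scheme $A\to U$ whose Kodaira--Spencer map is injective at every point;
\item a number field $E\subset\operatorname{End}(A)\otimes\Q$ of degree $\dim(A/U)$;
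\item an embedding $\tau\colon E\to\Qb$ such that the $\tau$-eigenspace of the Hodge bundle has rank one and is preserved by the Gauss--Manin connection along the leaves of $\F$.
\end{itemize}
\end{defi}

These data can be enumerated, since they are given by finitely many equations. The conditions involve only coherent cohomology, so they can be checked.

\begin{lem}\label{l:mod}
If $\F$ has a modular presentation, no invariant curve meets the image of $U$. If $\F$ is in case \emph{(3)} of Theorem~\ref{t:LPT} and $L$ is not $\Q$-effective, then $\F$ has a modular presentation.
\end{lem}

\begin{proof}
Suppose that a smooth connected algebraic curve $C\subset U$ is tangent to the foliation. The first cohomology of the fibres of $A$ over $C$ is a local system $\mathbb V$ of $E$-vector spaces of rank two. The Hodge line is a flat subbundle of $\mathbb V\otimes_{E,\tau}\C$, so this local system is reducible. Reducibility over an algebraically closed field does not depend on the embedding of $E$. Hence the monodromy group of $\mathbb V$ is solvable.

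By Deligne's theorem \cite[4.2.9]{De}, the identity component of the Zariski closure of this group is semisimple. So the monodromy is finite. By the theorem of the fixed part \cite[4.1.2]{De}, the Hodge structure is then locally constant on $C$. This contradicts the injectivity of the Kodaira--Spencer map.

In case (3), the image of $X$ in the orbifold has dimension two. Otherwise the leaves would be algebraic and Lemma~\ref{l:finite} would apply. Pull back the family described above to a generically finite cover of $X$, and remove a divisor. This gives the required data over $\C$. They are defined over a finitely generated $\Qb$-algebra, while $X$, $\F$, $E$ and $\tau$ are defined over $\Qb$. A general specialization gives a modular presentation.
\end{proof}

\section{The algorithm}\label{s:algo}

We first compute $X$, $L$ and the classes $V_S$. If $L=0$, Theorem~\ref{t:classes} bounds the degrees of the invariant curves. If $L\neq0$, we run four searches in parallel:
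\begin{itemize}
\item[(A)] for an integer $n\geq1$ and a divisor in $|nL|$;
\item[(B)] for a barrier, for $\F$ or for one of its finitely many Galois conjugates;
\item[(C)] for a Riccati presentation;
\item[(D)] for a modular presentation.
\end{itemize}
Any one of them, if it succeeds, gives a bound $b$ for the degrees of all the invariant curves. This follows from Propositions~\ref{p:eff} and~\ref{p:barrier} and from Lemmas~\ref{l:ric} and~\ref{l:mod}. For (B) we also use that automorphisms of $\C$ preserve invariance and degrees.

Given $b$, we compute the extactic polynomial of order $b$ \cite{Pe1}. If it is nonzero, every invariant curve of degree at most $b$ is one of its irreducible factors, and we test these factors. If it is zero, $\F$ has a rational first integral, which we find by elimination, trying the degrees in increasing order.

\begin{thm}\label{t:obstruction}
Suppose that the algorithm does not stop on a foliation $\F$ of degree $d$. Then all of the following hold.
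\begin{enumerate}
\item The Milnor numbers of the non-reduced singular points of $\F$ in $\PP^2$ add up to more than $d$.
\item The class $L$ is nonzero and nef, $K_X\cdot L>0$, and no positive multiple of $L$ is effective.
\item For $\F$ and for each of its Galois conjugates, the integral class $L$ is the class of a diffuse invariant current.
\item $\F$ is not transversely projective.
\end{enumerate}
\end{thm}

\begin{proof}
We have $L\neq0$, so (1) follows from Corollary~\ref{c:two}. Since (A) fails, $L$ is not $\Q$-effective, and Lemma~\ref{l:RR} gives (2). Since (B) fails, Proposition~\ref{p:barrier} and Lemma~\ref{l:diffuse} give (3).

Suppose finally that $\F$ is transversely projective. Case (1) of Theorem~\ref{t:LPT} is excluded by Lemma~\ref{l:closed}. In case (2), search (C) would succeed by Lemma~\ref{l:ric}. In case (3), search (D) would succeed by Lemma~\ref{l:mod}. This proves (4).
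\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A diffuse invariant current on $X$ projects to a diffuse invariant current on $\PP^2$. The theorem therefore follows from assertions (3) and (4) of Theorem~\ref{t:obstruction}.
\end{proof}

What remains of the Poincar\'e problem for invariant curves is thus a question about dynamics. Suppose that a reduced foliation on a rational surface has a diffuse invariant current whose class is rational, has square zero and is not $\Q$-effective. Must the foliation be transversely projective? A positive answer would show that the algorithm stops on every input.

\section*{Index of notation}

\noindent
\begin{tabular}{p{2.2cm}p{9.8cm}}
$\mathrm Z$, $\mathrm R$ & homogeneous field defining $\F$; radial field\\
$X$, $H$ & minimal reduction of singularities; pull-back of a line\\
$K_\F$, $N^*_\F$ & cotangent and conormal bundles of $\F$ on $X$\\
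$I$ & ideal of the singular scheme of $\F$ on $X$\\
$\mathscr S$, $S(C)$ & formal separatrices; those which are branches of $C$\\
$\rho$ & the map $H^1(X,\Omega^1_X)\to H^1(X,I\cdot K_\F)$\\
$L$ & generator of $\Pic X\cap\ker\rho$\\
$r_\gamma$ & cofactor of the separatrix $\gamma$ modulo $I$\\
$V_S$ & a class with $\rho(V_S)=\sum_{\gamma\in S}\delta(r_\gamma)$\\
$\mathscr P$ & unit vectors tangent to $\F$
\end{tabular}

\end{document}
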